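\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}_p}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
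\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}

\title{Direct products of free groups in Cremona groups\\ and in $\Aut(\C^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the faithful birational actions of a direct product of $n$ nonabelian free groups on complex varieties of dimension $n$: the variety is rational, and the action is conjugate to a product of M\"obius actions on $(\PP^1)^n$. We also prove that the group of all polynomial automorphisms of $\C^3$ does not contain $F_2\times F_2$. In both cases the main step is to show that a $p$-adic analytic foliation attached to the action is algebraic.
\end{abstract}

\section{Introduction}

The Cremona group $\Bir(\PP^n)$ and its subgroup $\Aut(\C^n)$ of polynomial automorphisms are two of the basic transformation groups of algebraic geometry. When $n=2$, their subgroups can be studied through actions on negatively curved spaces, namely a Bass--Serre tree for $\Aut(\C^2)$ \cite{Lamy} and the Picard--Manin space for $\Bir(\PP^2)$ \cite{Ca11}. In higher dimensions, the problem of deciding which finitely generated groups they contain, and in what ways, is much less well understood (see the introduction of \cite{Cor}). This is so even for $\Aut(\C^3)$. Lamy and Przytycki \cite{LP} used a CAT(0) complex to prove the Tits alternative for the tame subgroup, but that subgroup is proper \cite{SU}, and their complex says nothing about wild automorphisms.

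The rigidity theorems known in arbitrary dimension concern groups that carry a good deal of structure of their own. Cantat \cite{Ca14} proved that an $n$-dimensional variety $X$ is rational if $\Bir(X)$ contains $\PGL_{n+1}(\C)$. Cantat and Xie \cite{CX} reached the same conclusion for $\SL_{n+1}(\Z)$, using $p$-adic analysis and isoperimetric inequalities. Regeta, Urech and van Santen \cite{RUS} did so for connected solvable subgroups of derived length $2n$, and showed that these can be conjugated into a standard form. Free groups offer neither algebraic families nor property (T), and a single free group acts birationally in an enormous variety of ways. We shall show that commutation between free groups is nevertheless enough to force rigidity.

The basic example is obtained by choosing nonabelian free subgroups $D_1,\dots,D_n$ of $\PGL_2(\C)$ and letting $D_i$ act on the $i$-th coordinate of $(\PP^1)^n$. Our first theorem says that there are no other examples. No finite generation, regularity or bound on degrees is assumed.

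\begin{thmA}\label{t:A}
Let $X$ be a complex variety of dimension $n\ge 1$ and let $\Gamma_1,\dots,\Gamma_n$ be pairwise commuting subgroups of $\Bir(X)$, each containing a nonabelian free group. Then there is a birational map $X\dashrightarrow(\PP^1)^n$ that conjugates each $\Gamma_i$ into the $i$-th factor of $\PGL_2(\C)^n$. This map is unique up to composition with an element of $\PGL_2(\C)^n$.
\end{thmA}

Thus the group $F_2^n$ recognises rationality among $n$-dimensional varieties. When it acts by automorphisms, it determines the variety up to isomorphism.

\begin{corA}\label{c:B}
Let $X$ be a complex variety of dimension $n\geq 1$ and let $D$ be a direct product of $n$ nonabelian free groups.
\begin{enumerate}
\item If $D<\Bir(X)$, then $X$ is rational, the centraliser of $D$ is trivial, and the commensurator of $D$ is birationally conjugate into $\Aut((\PP^1)^n)$.
\item If $D<\Aut(X)$, then $X\cong(\PP^1)^n$.
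\end{enumerate}
\end{corA}

Following Horbez and Wade \cite{HW}, call the largest $k$ for which a group contains $F_2^k$ its \emph{product rank}. By the first part of the corollary, Theorem~\ref{t:A} describes the products in $\Bir(\PP^n)$ with the maximal number of factors. By the second part, the automorphism group of an affine $n$-fold has product rank at most $n-1$. This bound is attained by the cone over the Segre embedding of $(\PP^1)^{n-1}$. It is also attained by the smooth threefold $\SL_2(\C)$, through left and right multiplication. Affine space behaves differently.

\begin{thmA}\label{t:C}
The group $\Aut(\C^3)$ does not contain $F_2\times F_2$.
\end{thmA}

Since $\Aut(\C^4)$ contains $\SL_2(\Z)\times\SL_2(\Z)$, the dimension in Theorem~\ref{t:C} cannot be increased. The theorem excludes many familiar groups from $\Aut(\C^3)$, along with all their subgroups of finite index. Examples are the braid groups on five or more strands, the mapping class groups of closed orientable surfaces of genus at least two, and $\Out(F_N)$ for $N\ge3$. For $n\ge4$ the product rank of $\Aut(\C^n)$ lies between $\lfloor n/2\rfloor$ and $n-1$, and we do not determine it here.

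\subsection*{Techniques and proofs}

Both proofs use the $p$-adic method of \cite{BL, Bell, CX}, which replaces a group of algebraic transformations by a Lie algebra of analytic vector fields on a polydisc. The local theory is set out in Section~\ref{s:local}. For birational actions, the first difficulty is to find an invariant polydisc. In Section~\ref{s:localise} we find one by counting words in the partial actions over finite fields that Cornulier used to prove that Cremona groups are sofic \cite{Cor}.

In the setting of Theorem~\ref{t:A}, the action on the polydisc is a product of one-variable actions, but only in analytic coordinates. We return to algebraic geometry in Section~\ref{s:A} by way of fixed points. A nonabelian group of maps of a disc contains a nontrivial element with a fixed point. In $n$ variables this element fixes a coordinate hypersurface pointwise, so that hypersurface is algebraic. Its translates give infinitely many divisors that are invariant under the other factors, and from these we obtain rational coordinates.

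This argument is not available for Theorem~\ref{t:C}, as the example of $\SL_2(\C)$ shows. We study instead the growth of degrees along random walks. In Section~\ref{s:drift} we deduce from the Hodge index theorem that, of two commuting groups in dimension three, one has subexponential growth. In Section~\ref{s:zero} we prove by a transcendence argument that the $p$-adic orbits of such a group are as large as its algebraic orbits. These facts are combined in Section~\ref{s:C} to show that the other group has bounded degree. It would then give an action of $\SL_2(\C)$ on $\C^3$ with an open orbit, which is impossible.

\section{Free groups of $p$-adic analytic maps}\label{s:local}

\subsection{Conventions}

Varieties are irreducible, reduced and separated. A birational map $g$ acts on functions by $gf=f\circ g^{-1}$. To \emph{shrink} a nonabelian free group is to replace it by a nonabelian subgroup, for example a subgroup of finite index or a nontrivial normal subgroup. We record two elementary facts.

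\begin{lemma}\label{l:coset}
In a free group with a fixed basis, a coset of a cyclic subgroup contains at most $2r+1$ elements of length at most $r$.
\end{lemma}

\begin{proof}
If $c\ne1$ and both $gc^i$ and $gc^j$ have length at most $r$, then $|i-j|\le|c^{i-j}|\le2r$.
\end{proof}

\begin{lemma}[Artin]\label{l:artin}
Suppose that $G$ acts on a field $K$ and that $f_1,\dots,f_k\in K$ are linearly independent over $K^G$. Then the vectors $(gf_i)_{g\in G}$ are linearly independent over $K$.
\end{lemma}

\begin{proof}
Take a shortest relation $\sum c_i\,gf_i=0$, valid for all $g$, with some $c_i$ equal to $1$. Applying an element of $G$ and subtracting shows that every $c_i$ lies in $K^G$. Setting $g=1$ gives a contradiction.
\end{proof}

\subsection{Logarithms and charts}\label{ss:log}

Let $p$ be an odd prime. Let $T=\Q_p\langle t_1,\dots,t_m\rangle$ be the Tate algebra with its Gauss norm, and let $\M$ be its field of fractions. We write $\G(T)$ for the group of continuous $\Q_p$-algebra automorphisms $g$ of $T$ with $gt_i-t_i\in p\Z_p\langle t\rangle$ for all $i$. Equivalently, $\|g-1\|\le1/p$.

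We use the following standard facts (see \cite{Poo, CX} and \cite[Chapter II, \S8]{Bou}). For $g\in\G(T)$, the operator $\xi_g=\log g$ is a derivation $\sum a_i\partial_i$ with $a_i\in T$. It satisfies $\max\|a_i\|=\|\xi_g\|=\|g-1\|$ and $g=\exp\xi_g$. Commuting elements have commuting logarithms, and $\xi_g$ kills every element of $\M\otimes\Qbar$ that $g$ fixes. Finally, the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{e:bch}
\xi_{gh}=\xi_g+\xi_h+\zeta,\qquad \|\zeta\|<\max(\|\xi_g\|,\|\xi_h\|)\quad(g\neq 1),
\end{equation}
where $\zeta$ is a convergent series of iterated brackets of $\xi_g$ and $\xi_h$.

Suppose that $v_1,\dots,v_m$ are analytic coordinates centred at a point of $\Z_p^m$. For large $a$, the functions $u_i=p^{-a}v_i$ identify a neighbourhood of that point with the closed unit polydisc. Restriction gives an injection $T\to T'=\Q_p\langle u\rangle$ of norm at most $1$. If $j$ is large, every $g$ with $\|g-1\|\le p^{-j}$ preserves this neighbourhood and defines an element of $\G(T')$. In a finitely generated subgroup of $\G(T)$ these elements form a subgroup of finite index, because the successive quotients of the filtration by $j$ are elementary abelian $p$-groups. We refer to this process as \emph{passing to a chart}.

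\begin{lemma}\label{l:ring}
Let $\OO$ be the local ring of a smooth $\Z_p$-scheme at an $\F_p$-point, with maximal ideal $\mathfrak m=(p,y_1,\dots,y_m)$, where $m$ is the relative dimension. The substitution $y=pt$ embeds $\OO$ in $\Z_p\langle t\rangle$. The $\Z_p$-automorphisms of $\OO$ that are trivial on $\OO/\mathfrak m^2$ form a subgroup of finite index, and this subgroup embeds in $\G(T)$ compatibly with its action on $\OO$.
\end{lemma}

\begin{proof}
The completion of $\OO$ is $\Z_p[[y]]$, the ring $\OO/\mathfrak m^2$ is finite, and the substitution sends $\mathfrak m^2$ into $p^2\Z_p\langle t\rangle$.
\end{proof}

\subsection{Commuting groups}

For $H<\G(T)$, let $L(H)$ be the Lie algebra over $\Q_p$ generated by the $\xi_h$ with $h\in H$. Let $V(H)=\M L(H)$, a subspace of $\bigoplus\M\partial_i$ that is closed under brackets. A nonabelian free group $H<\G(T)$ is \emph{minimal} if $V(H')=V(H)$ for every nonabelian $H'<H$. Any nonabelian free subgroup of $\G(T)$ can be shrunk to a minimal one of rank two.

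\begin{lemma}\label{l:cent}
For $H<\G(T)$, let $\K\subset\M$ be the field of functions killed by $L(H)$, and let
\[\mathfrak c=\{\eta\in V(H):[\eta,L(H)]=0\}.\]
Then $\mathfrak c$ is a Lie algebra over $\K$, and elements of $\mathfrak c$ that are linearly independent over $\K$ are linearly independent over $\M$.
\end{lemma}

\begin{proof}
Elements of $V(H)$ kill $\K$, which gives the first claim. Suppose that $\eta_0=\sum c_i\eta_i$, where $\eta_0\in\mathfrak c$ and the $\eta_i\in\mathfrak c$ are independent over $\M$. Bracketing with $\xi\in L(H)$ gives $\sum\xi(c_i)\eta_i=0$, so $c_i\in\K$.
\end{proof}

\begin{lemma}\label{l:three}
Let $H,H_1,\dots,H_k<\G(T)$ commute pairwise. If each $H_j$ is minimal and $V(H_j)\subset V(H)$, then $\dim\sum_jV(H_j)\ge3k$.
\end{lemma}

\begin{proof}
In the notation of Lemma~\ref{l:cent}, the $\mathfrak g_j=\K L(H_j)$ are commuting subalgebras of $\mathfrak c$. Dimensions over $\K$ of subspaces of $\mathfrak c$ agree with the dimensions of their $\M$-spans.

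By \eqref{e:bch}, the logarithm of any element of $[H_j,H_j]$ lies in the closure of $[L(H_j),L(H_j)]$. An $\M$-subspace is defined by linear equations with coefficients in $T$, so it meets $\bigoplus T\partial_i$ in a closed set. Minimality therefore gives $V(H_j)=\M[L(H_j),L(H_j)]$. Hence $\mathfrak g_j$ is perfect, and it is nonzero. Levi subalgebras of the $\mathfrak g_j$ have dimension at least three, and their sum is direct because they are semisimple and commute.
\end{proof}

\begin{proposition}\label{p:lines}
If $H_1,\dots,H_m$ are pairwise commuting minimal subgroups of $\G(T)$, where $m$ is the number of variables, then the $V(H_i)$ are $m$ independent lines.
\end{proposition}

\begin{proof}
For a set $I$ of indices put $V_I=\sum_{i\in I}V(H_i)$, and let $V$ be the sum of all the $V(H_i)$. Choose $I$ minimal with $V_I=V$ and let $J$ be its complement. Choose $I'\subset I$ minimal with $V_J+V_{I'}=V$, and put $I''=I\smallsetminus I'$.

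Lemma~\ref{l:three} gives $\dim V_J\ge3|J|$ and $\dim V_{I''}\ge3|I''|$. Now add the spaces indexed by $I'$ one at a time, either to $V_J$ or to $V_{I''}$. The dimension increases at each step, by minimality of $I'$ in the first case and of $I$ in the second. Therefore
\[
m\ \ge\ |I'|+\tfrac32\big(|J|+|I''|\big)\ =\ m+\tfrac12\big(|J|+|I''|\big).
\]
So $J$ is empty, which means that no $V(H_i)$ lies in the sum of the others. Starting from $V(H_i)$ and adding the others one at a time, we get $m\ge\dim V\ge\dim V(H_i)+m-1$. The result follows.
\end{proof}

\section{Localising a birational action}\label{s:localise}

The next proposition places several free groups on a single polydisc. The subgroups that it provides may have infinite index, which does not matter for our purposes.

\begin{proposition}\label{p:localise}
Let $X$ be a complex variety of dimension $n\ge1$ and let $D_1,\dots,D_k<\Bir(X)$ be nonabelian free groups. After shrinking the $D_i$ and replacing $X$ by a smooth affine open subset, there are an odd prime $p$ and an isomorphism $\C\cong\Qbar$ with the following properties.
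\begin{enumerate}
\item The variety $X$ and the groups $D_i$ are defined over $\Q_p$.
\item There is an embedding $\Q_p[X]\subset T=\Q_p\langle t_1,\dots,t_n\rangle$ whose image contains every $t_j$.
\item The action of $\langle D_1,\dots,D_k\rangle$ on $\Q_p(X)$ extends to an embedding of this group in $\G(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that each $D_i$ has rank two. Let $S$ consist of bases of the $D_i$ and their inverses. Choose a finitely generated ring $R\subset\C$ and a smooth affine model $\X$ over $R$ of an open subset of $X$, with geometrically irreducible fibres. After enlarging $R$, each $s\in S$ is an open immersion $U_s\to\X$ on an open subscheme $U_s$ that meets every fibre.

By Cassels' theorem \cite{Cas}, $R$ embeds in $\Z_p$ for infinitely many $p$. By the Lang--Weil estimates \cite{LW}, there is a constant $C$ such that, for all large such $p$,
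\[
p^n/2\le|\X(\F_p)|\le2p^n,\qquad|(\X\smallsetminus U_s)(\F_p)|\le Cp^{n-1}.
\]

Say that a word $s_r\cdots s_1$ is \emph{defined} at $x\in\X(\F_p)$ if $x\in U_{s_1}$, $s_1x\in U_{s_2}$, and so on. Each $s$ is injective on $U_s(\F_p)$, so a word of length $r$ fails to be defined at no more than $rCp^{n-1}$ points.

Take $r=\lceil(n+1)\log_3p\rceil$. Then $D_i$ has at least $p^{n+1}$ reduced words of length $r$. The number of points at which more than half of them are undefined is at most $2rCp^{n-1}$. For large $p$ we have $2krCp^{n-1}<p^n/2$. So there is a point $x$ at which, for every $i$, at least half of these words are defined.

For each $i$, at least $p/4$ of these words send $x$ to one and the same point, and $p/4>2r+1$ when $p$ is large. If $w$ and $w'$ are two of them, then $w^{-1}w'$ preserves the local ring $\OO$ of $\X_{\Z_p}$ at $x$. By Lemma~\ref{l:coset}, these elements do not all lie in a cyclic subgroup. Thus a nonabelian subgroup of each $D_i$ preserves $\OO$.

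Now apply Lemma~\ref{l:ring}, with the $y_j$ chosen in the coordinate ring of $\X_{\Z_p}$. Finally, extend $R\to\Q_p$ to an isomorphism $\C\to\Qbar$.
\end{proof}

\section{Algebraic leaves and the proof of Theorem A}\label{s:A}

\subsection{Fixed points and invariant divisors}

\begin{lemma}\label{l:zero}
Let $H$ be a nonabelian subgroup of $\G(\Q_p\langle u\rangle)$, where $u$ is a single variable, and write $\xi_h=a_h\partial_u$. Then, for some $h\ne1$, the series $a_h$ has a zero $z\in\Qbar$ with $|z|\le1$.
\end{lemma}

\begin{proof}
Suppose not. By Weierstrass preparation, for every $h\ne1$ we have $a_h=c_h(1+p\phi_h)$ with $c_h\in\Q_p^\times$ and $\phi_h\in\Z_p\langle u\rangle$. Choose $g$ with $|c_g|$ maximal. Given $h\ne1$, there is an integer $l$ with $|c_h-lc_g|<|c_h|$. Then $\|l\xi_g\|=\|\xi_h\|$ and $\|\xi_h-l\xi_g\|<\|\xi_h\|$. By \eqref{e:bch}, $\|\xi_{hg^{-l}}\|<\|\xi_h\|$.

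The norms are powers of $p$, so iterating this step expresses $h$ as a limit of powers of $g$. Hence $H$ is abelian, a contradiction.
\end{proof}

The next lemma is a simple variant for groups of a theorem of Cantat on invariant hypersurfaces \cite{Ca10}; see also \cite{BMT}. A prime divisor is called invariant if its valuation is invariant.

\begin{lemma}\label{l:divisors}
Let $Y$ be a smooth complex projective variety and let $G<\Bir(Y)$ be finitely generated. Suppose that $Y$ has infinitely many $G$-invariant prime divisors $Z_l$, all defined over one finitely generated field. Then $[G,G]$ fixes a nonconstant rational function.
\end{lemma}

\begin{proof}
Let $k_0$ be a finitely generated field of definition for $Y$, $G$ and the $Z_l$. The group $\mathrm{Pic}(Y_{k_0})$ is finitely generated, by the Mordell--Weil and N\'eron--Severi theorems \cite{Lang}. So the group $P$ of principal divisors supported on the $Z_l$ has infinite rank.

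If $\mathrm{div}(f)\in P$ and $s$ is a generator of $G$, then $\mathrm{div}(sf/f)$ is supported on the finitely many divisors contracted by $s^{-1}$. Thus $\mathrm{div}(f)\mapsto(\mathrm{div}(sf/f))_s$ maps $P$ to a finitely generated group, and has a nontrivial kernel. This gives a nonconstant $f$ on which $G$ acts by a character.
\end{proof}

\begin{proposition}\label{p:integrals}
Let $D_1,\dots,D_n<\Bir(X)$ be pairwise commuting nonabelian free groups, where $n=\dim X$. After shrinking the $D_i$, there are algebraically independent functions $f_1,\dots,f_n\in\C(X)$ such that $f_i$ is fixed by $G_i=\prod_{j\ne i}D_j$ and $\C(X)^{G_i}$ is algebraic over $\C(f_i)$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{p:localise}, and shrink the $D_i$ to be minimal and of rank two. Choose nontrivial elements $\gamma_i\in D_i$. By Proposition~\ref{p:lines}, the commuting vector fields $\xi_{\gamma_i}$ are independent at some point of $\Z_p^n$. Their flows define analytic coordinates near that point.

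Pass to the corresponding chart, with coordinates $u_1,\dots,u_n$, and replace the $D_i$ by subgroups of finite index. For $h\in D_i$, the field $\xi_h$ is a multiple of $\partial_{u_i}$ and commutes with $\partial_{u_j}$ for $j\ne i$. Hence
\begin{equation}\label{e:split}
\xi_h=a_h(u_i)\,\partial_{u_i}\qquad(h\in D_i).
\end{equation}
Moreover, a power $\gamma\in D_1$ of $\gamma_1$ acts as a translation $u_1\mapsto u_1+c$ with $c\ne0$.

Lemma~\ref{l:zero} provides $h\in D_1\smallsetminus\{1\}$ and $z$ with $a_h(z)=0$. Let $\ord_z$ be the order of vanishing along the slice $u_1=z$, regarded as a valuation on $\C(X)$. By \eqref{e:split}, $hf-f$ vanishes on this slice for every Tate series $f$. Since $h\neq1$, some $ht_j-t_j$ is a nonzero rational function. So $\ord_z$ is nontrivial on $\C(X)$.

This valuation is nonnegative on $\C[X]$, so its centre is a proper subvariety $Z_0\subset X$. The restrictions of $t_1,\dots,t_n$ to the slice have Jacobian rank $n-1$, so $\dim Z_0\ge n-1$. Thus $Z_0$ is a prime divisor, and $\ord_z$ is a multiple of its valuation.

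The translates of $\ord_z$ by the powers of $\gamma$ are the valuations $\ord_{z+lc}$ with $l\in\Z$. For the same reasons, these define prime divisors $Z_l\subset X$. Infinitely many of the $Z_l$ are distinct, because a nonzero Tate series vanishes on only finitely many of the slices. They are all defined over a common field of definition of $X$, $Z_0$ and $\gamma$. They are invariant under $G_1$, which fixes $u_1$. Applying Lemma~\ref{l:divisors} to a smooth compactification of $X$, we obtain a nonconstant function $f_1$ fixed by $[G_1,G_1]$.

Construct $f_2,\dots,f_n$ in the same way, and then replace each $D_j$ by $[D_j,D_j]$. By \eqref{e:split}, any rational function fixed by $G_i$ is killed by $\partial_{u_j}$ for $j\ne i$, so its differential is a multiple of $du_i$. As the $t_j$ form a transcendence basis of $\C(X)$, the Jacobian criterion gives both conclusions.
\end{proof}

\subsection{The product structure}

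\begin{lemma}\label{l:model}
Let $\Gamma<\PGL_2(\C)^n$ be Zariski dense. If a birational map $\phi\colon(\PP^1)^n\dashrightarrow Y$ conjugates $\Gamma$ into $\Aut(Y)$, then $\phi$ is an isomorphism.
\end{lemma}

\begin{proof}
The set where $\phi$ fails to be a local isomorphism is a proper closed $\Gamma$-invariant subset, hence is empty. So $\phi$ is an open immersion of a projective variety.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Choose nonabelian free subgroups $D_i<\Gamma_i$ as in Proposition~\ref{p:integrals}. Let $K_i$ be the algebraic closure of $\C(X)^{G_i}$ in $K=\C(X)$. It is a finite extension of $\C(f_i)$ and is preserved by every $D_j$. After passing to subgroups of finite index, $G_i$ acts trivially on $K_i$ for every $i$.

An element of $D_i$ that acts trivially on $K_i$ fixes $f_1,\dots,f_n$. It therefore has finite order, and so is trivial. Thus $D_i$ acts faithfully on the smooth projective curve with function field $K_i$. Curves of positive genus have virtually abelian automorphism groups, so $K_i=\C(x_i)$ for some $x_i$. Being nonsolvable, $D_i$ is Zariski dense in $\PGL_2(\C)$.

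The field $K$ is finite over $\C(x_1,\dots,x_n)$. Let $Y\to(\PP^1)^n$ be the normalisation in $K$. The group $D_1\times\dots\times D_n$ acts by automorphisms on both varieties, so the branch locus is a proper closed invariant subset of $(\PP^1)^n$. Hence it is empty. Since $(\PP^1)^n$ is simply connected, $K=\C(x_1,\dots,x_n)$.

Now write $g\in\Gamma_i$ as $(g_1,\dots,g_n)$ in these coordinates. For $j\ne i$, the map $g$ commutes with $D_j$, and hence with the whole $j$-th factor $\PGL_2(\C)$. Consequently $g_i$ depends only on $x_i$. For $j\neq i$, the function $g_j$ depends only on $(x_i,x_j)$ and is $\PGL_2(\C)$-equivariant in $x_j$. The only equivariant self-map of $\PP^1$ is the identity, so $g_j=x_j$. Thus $g$ lies in the $i$-th factor.

Two conjugating maps differ by an automorphism of $(\PP^1)^n$, by Lemma~\ref{l:model}. This automorphism normalises each factor, so it lies in $\PGL_2(\C)^n$.
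\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:B}]
By Theorem~\ref{t:A}, $D$ is conjugate to a Zariski dense subgroup of $\PGL_2(\C)^n$. Part (2) now follows from Lemma~\ref{l:model}. Subgroups of finite index in $D$ are also dense, so the same lemma shows that any birational map commensurating $D$ is an automorphism of $(\PP^1)^n$. An automorphism that commutes with a dense subgroup is trivial.
\end{proof}

\section{The drift of commuting groups in dimension three}\label{s:drift}

The degree of a polynomial automorphism is the largest degree of its coordinates, and it is submultiplicative. Let $\mu$ be a finitely supported symmetric probability measure on $\Aut(\C^n)$ and let $w_r$ have law $\mu^{*r}$. The \emph{drift} of $\mu$ is
\[
\ell(\mu)=\lim_{r\to\infty}\tfrac1r\,\mathbb E\log\deg w_r .
\]
By Kingman's theorem, $\frac1r\log\deg w_r\to\ell(\mu)$ in probability, and by symmetry the same holds for $w_r^{-1}$. (See \cite{DT} for a study of this quantity.)

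\begin{proposition}\label{p:drift}
Let $\mu_A$ and $\mu_B$ be finitely supported symmetric probability measures on commuting subgroups $A$ and $B$ of $\Aut(\C^3)$. Then $\ell(\mu_A)=0$ or $\ell(\mu_B)=0$.
\end{proposition}

As in the theory of surfaces \cite{Ca11}, the proof rests on the hyperbolicity supplied by the Hodge index theorem. Given finitely many automorphisms $g$, take a smooth projective model on which they all become morphisms to $\PP^3$, and put $L_g=g^*\OO(1)$. These classes are nef and big. The intersection numbers $[f,g,h]=L_f\cdot L_g\cdot L_h$ are positive, do not depend on the model, and are invariant under simultaneous right multiplication. In particular $[g,g,h]=\deg(hg^{-1})$. Define
\[
\beta(g,h)=\frac{[1,g,h]}{\deg g\,\deg h}.
\]

\begin{lemma}\label{l:beta}
For all $g,h,g_0,\dots,g_k\in\Aut(\C^3)$,
\begin{gather}
\frac{\deg(hg^{-1})}{2\deg(g^{-1})\deg h}\ \le\ \beta(g,h)\ \le\ \frac{\deg(hg^{-1})\deg(g^{-1})}{\deg g\,\deg h},\label{e:beta}\\
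\beta(g_0,g_k)\ \le\ (k^2+2)\max_j\beta(g_{j-1},g_j).\label{e:chain}
\end{gather}
\end{lemma}

\begin{proof}
The class $\deg(hg^{-1})L_g-L_h$ is effective. Intersecting it with $L_1\cdot L_g$ gives the upper bound in \eqref{e:beta}.

By the Hodge index theorem, the form $\langle u,v\rangle=L_f\cdot u\cdot v$ has at most one positive eigenvalue. Put $o=L_1$. Scale the form so that $\langle o,o\rangle=1$, and scale each class $u=L_g$ so that $\langle o,u\rangle=1$. Then $u=o+u'$ with $u'\in o^\perp$. The negative of the form defines a seminorm on $o^\perp$, and $|u'|\le1$ because $\langle u,u\rangle\ge0$. Hence
\begin{equation}\label{e:hodge}
\langle u,v\rangle\le2,\qquad 2\langle u,v\rangle=|u'-v'|^2+\langle u,u\rangle+\langle v,v\rangle .
\end{equation}

Take $f=g$, and let $u,v$ correspond to $g,h$. Then the inequality in \eqref{e:hodge} reads
\[[g,1,1]\,[g,g,h]\le2\,[g,g,1]\,[g,1,h],\]
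which is the lower bound in \eqref{e:beta}.

Now take $f=1$, so that $\langle u,v\rangle=\beta(g,h)$. Let $u_j$ correspond to $g_j$, and let $\theta$ be the maximum in \eqref{e:chain}. The identity in \eqref{e:hodge} gives $|u'_{j-1}-u'_j|^2\le2\theta$ and $\langle u_j,u_j\rangle\le2\theta$. Therefore $2\langle u_0,u_k\rangle\le2\theta k^2+4\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:drift}]
Suppose that $\ell=\min(\ell(\mu_A),\ell(\mu_B))>0$. Let $\Lambda$ be the largest degree of an element in the support of either measure, and fix an integer $q$ with $q\ell>\log\Lambda$.

Run two $\mu_A$-walks and one $\mu_B$-walk independently, multiplying on the left. Let $a_i$, $a_i'$ and $b_i$ be their positions at time $ir$, for $0\le i\le q$. All estimates below hold with probability tending to $1$ as $r\to\infty$.

The element $a_ib_j$ is the $r$-th step of a walk with the symmetric law $\mu_A^{*i}*\mu_B^{*j}$. Let $\ell_{ij}$ be the drift of this law. Then $a_ib_j$ and its inverse both have degree $e^{r\ell_{ij}+o(r)}$. We have $(a_ib_j)(a_i'b_j^{-1})=a_ia_i'$, and the two factors on the left have the same law. Taking expectations of logarithmic degrees gives $\ell_{ij}\ge i\,\ell(\mu_A)$. Similarly $\ell_{ij}\ge j\,\ell(\mu_B)$.

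Consider the chain
\[
a_q,\ a_qb_1,\dots,\ a_qb_q,\ a_{q-1}b_q,\dots,\ b_q,\ a_1'b_q,\dots,\ a_q'b_q,\ a_q'b_{q-1},\dots,\ a_q'.
\]
It has $4q$ steps, and each of its terms has degree at least $e^{rq\ell+o(r)}$. Since $A$ and $B$ commute, consecutive terms $g,h$ satisfy $\deg(hg^{-1})\le\Lambda^r$. The upper bound in \eqref{e:beta}, together with \eqref{e:chain}, gives
\[
\beta(a_q,a_q')\le e^{-r(q\ell-\log\Lambda)+o(r)}.
\]
On the other hand, $a_q'a_q^{-1}$ has law $\mu_A^{*2qr}$. So the lower bound in \eqref{e:beta} gives $\beta(a_q,a_q')\ge e^{-o(r)}$. This is a contradiction.
\end{proof}

\section{Orbits of groups with zero drift}\label{s:zero}

In this section the dimension $n$ is arbitrary. Because the argument is arithmetic, we treat transcendental coefficients as extra variables.

Let $R\subset\C$ be a finitely generated ring. After localising, we may assume that $R$ is \'etale over a polynomial ring $\Z[\tau_1,\dots,\tau_e]$. Put $\A=R[x_1,\dots,x_n]$, $K=\Frac\A$ and $m=e+n$. Fix an odd prime $p$ and an $\F_p$-point of $\Spec R$, lying over the reduction of $\tau^0\in\Z^e$. Apply Lemma~\ref{l:ring} at the point $x=0$ above it. We obtain
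\[
\A\subset\Z_p\langle t_1,\dots,t_m\rangle,\qquad(\tau-\tau^0,x)=pt .
\]
Since $\Spec\A$ has finitely many $\F_p$-points, every $H<\Aut_R(\A)$ has a subgroup of finite index that lies in $\G(T)$.

Call a nonabelian free group $H<\Aut_R(\A)$ \emph{steady} if all its nonabelian subgroups have the same fixed field in $K$. Subfields of a finitely generated field satisfy the ascending chain condition, so any nonabelian free group can be shrunk to a steady one of rank two. The fixed field of a steady group is algebraically closed in $K$, because an element algebraic over it is fixed by a subgroup of finite index.

A free group of rank two with a chosen basis has \emph{zero drift} if the uniform measure on the basis elements and their inverses does.

\begin{proposition}\label{p:alg}
Let $H<\Aut_R(\A)$ be a steady free group of rank two with zero drift, and let $H_0<H$ be a subgroup of finite index that lies in $\G(T)$. Then
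\[\dim V(H_0)\ \ge\ \mathrm{tr.deg}(K/K^H).\]
\end{proposition}

We shall use the determinant method of Bombieri and Pila \cite{BP}. Two preliminary estimates are needed, one arithmetic and one geometric.

\subsection{Sizes}

Fix ring generators of $R$. For $f\in\A$, let $\size f$ be the least $\sigma\ge1$ with the following property: $f$ is an integer polynomial in these generators and the $x_i$, of degree at most $\sigma$, whose coefficients have absolute sum at most $e^\sigma$.

The size of a product is at most the sum of the sizes. The size of a sum of $k$ terms is at most $\log k$ plus the largest size. By substitution, for $h\in\Aut_R(\A)$,
\begin{equation}\label{e:subst}
\size(hx_i)\le E\ \text{ for all } i\quad\Longrightarrow\quad\size(hf)\le2E\size f .
\end{equation}

\begin{lemma}\label{l:liouville}
For each chart there is a constant $C$ such that the Gauss norm in that chart satisfies $\|f\|\ge e^{-C\size f}$ for all nonzero $f\in\A$.
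\end{lemma}

\begin{proof}
Write $z=(\tau,x)$, so that $K$ is finite over $\Q(z)$. Fix a basis of this extension. The generators of $\A$ act by matrices with entries in $Q^{-1}\Z[z]$, for some nonzero $Q\in\Z[z]$.

Let $\sigma=\lceil\size f\rceil$. Then $Q^\sigma f$ acts by a matrix over $\Z[z]$ whose entries have degree $O(\sigma)$ and coefficients $e^{O(\sigma)}$. The determinant $P$ of this matrix is nonzero and obeys bounds of the same form. By the Cayley--Hamilton theorem, $P\in f\A$. Elements of $\A$ have norm at most $1$, so $\|f\|\ge\|P\|$.

In the coordinates $z$, the chart contains a polydisc of some radius $p^{-b}$ centred in $\Z_p^m$. Hence $\|P\|\ge p^{-b\deg P}\max|c|_p$, where $c$ ranges over the coefficients of $P$. Finally, $|c|_p\ge1/|c|$ for every nonzero integer $c$.
\end{proof}

The passage from degrees to sizes in the next lemma is a block argument of the kind used to bound arithmetic degrees \cite{Mat}.

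\begin{lemma}\label{l:measure}
Let $H$ be free of rank two with zero drift, let $H_0$ have finite index in $H$, and let $\varepsilon>0$. For arbitrarily large $r$ there is a probability measure $\nu$ on $H_0$ such that:
\begin{enumerate}
\item $\size(g^{\pm1}x_i)\le e^{\varepsilon r}$ for all $i$ and all $g$ in the support of $\nu$;
\item every coset of a cyclic subgroup has mass at most $2[H:H_0](2r+1)(\sqrt3/2)^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an even $k$ with $\mathbb E\log\deg w_k\le\varepsilon k/2$. For $r=qk$, write $w_r=b_1\cdots b_q$, where the $b_j$ are independent copies of $w_k$. Each $b_jx_i$ is one of finitely many polynomials over $R$, and has degree at most $\deg b_j^{-1}$. So the numbers $\sigma_j=\max_i\size(b_1\cdots b_jx_i)$ satisfy $\sigma_j\le\deg(b_j^{-1})\,\sigma_{j-1}+C_k$, for a constant $C_k$. Therefore
\[\sigma_q\le(1+qC_k)\prod_j\deg b_j^{-1}.\]
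By the law of large numbers and symmetry, $w_r$ satisfies the bounds in (1) with probability tending to $1$.

The probability that $w_r\in H_0$ equals the probability that two independent copies of $w_{r/2}$ lie in the same coset of $H_0$. This is at least $1/[H:H_0]$. Let $\nu$ be the law of $w_r$ conditioned on both events. By Kesten's theorem \cite{Kes}, $\Prob(w_r=g)\le(\sqrt3/2)^r$ for every $g$. So (2) follows from Lemma~\ref{l:coset}.
\end{proof}

\subsection{Escape from subvarieties}

The following is a probabilistic form of the escape lemma of Eskin, Mozes and Oh \cite{EMO}, adapted to maps of varying degree.

\begin{lemma}\label{l:escape}
Let $H$ be a free group of polynomial automorphisms over an algebraically closed field. Suppose that $H$ preserves a closed subvariety $Z$ of dimension $N\ge1$, and that $y\in Z$ has a dense orbit in $Z$ under every nonabelian subgroup of $H$.

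Let $\nu$ be a probability measure on $H$, supported on elements with $\deg g^{\pm1}\le E$, where $E\ge2$. Suppose that every coset of a cyclic subgroup has mass at most $\eta\le1$. If $P$ is a polynomial of degree at most $\delta$ that does not vanish identically on $Z$, then
\[
\nu^{*N}\{g:P(gy)=0\}\le(E\delta)^C\,\eta^{2^{1-N}},
\]
where $\delta\geq 1$ and $C$ depends only on $Z$.
\end{lemma}

\begin{proof}
Let $m_j$ be the law of $gy$ when $g$ has law $\nu^{*j}$. We show by induction on $j$ that
\begin{equation}\label{e:escape}
m_{j+1}(W)\le(E\deg W)^{C_j}\,\eta^{2^{-j}}
\end{equation}
for every closed irreducible $W\subsetneq Z$ of dimension at most $j$. We may assume that $W$ meets $Hy$. The density hypothesis then implies that the stabiliser of $W$ is cyclic. This already proves the case $j=0$.

For $j\ge1$, let $g$ and $g'$ be independent with law $\nu$. The Cauchy--Schwarz inequality gives
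\[
m_{j+1}(W)^2\le\mathbb E\,m_j\big(g^{-1}W\cap g'^{-1}W\big).
\]
For fixed $g$, the elements $g'$ with $g'^{-1}W=g^{-1}W$ form a coset of a cyclic subgroup. So this event has probability at most $\eta$. Outside it, the intersection has dimension at most $j-1$. By B\'ezout's theorem, the degrees of its components sum to at most $\Delta=(E^j\deg W)^2$. By induction,
\[m_{j+1}(W)^2\le\eta+\Delta(E\Delta)^{C_{j-1}}\eta^{2^{1-j}},\]
which proves \eqref{e:escape}.

To finish, apply \eqref{e:escape} with $j=N-1$ to the components of $Z\cap\{P=0\}$. Their degrees sum to at most $\delta\deg Z$.
\end{proof}

\subsection{The proof of Proposition~\ref{p:alg}}

Put $F=K^H$, $N=\mathrm{tr.deg}(K/F)$ and $d=\dim V(H_0)\ge1$. Suppose that $d<N$. Near a general point of $\Z_p^m$, the space $V(H_0)$ is an involutive analytic distribution of rank $d$. By the Frobenius theorem we can pass to a chart, replacing $H_0$ by a subgroup of finite index, so that $\A\subset\Z_p\langle u_1,\dots,u_m\rangle$ and $H_0$ fixes $u_{d+1},\dots,u_m$.

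\medskip
\noindent\emph{A nonzero determinant.}
The subring $F[x_1,\dots,x_n]$ of $K$ defines a closed $H$-invariant subvariety $Z\subset\mathbb A^n_F$ of dimension $N$. It is geometrically irreducible because $F$ is algebraically closed in $K$. Let $y\in Z(K)$ be the tautological point, so that $f(gy)=g^{-1}f$. By Lemma~\ref{l:artin} and steadiness, $y$ has a dense orbit in $Z_{\overline K}$ under every nonabelian subgroup of $H$.

Let $\nu$ be given by Lemma~\ref{l:measure}, and put
\[E=e^{\varepsilon r},\qquad\delta=\lceil E^{2dN}\rceil.\]
If $\varepsilon$ is small enough, the bound in Lemma~\ref{l:escape} tends to $0$ as $r\to\infty$. Fix such an $\varepsilon$, and let $S\subset H_0$ be the support of $\nu^{*N}$. For large $r$, every polynomial of degree at most $\delta$ that vanishes on $Sy$ vanishes on $Z_{\overline K}$.

Choose $N$ of the $x_i$ that are algebraically independent over $F$. Let $f_1,\dots,f_J$ be the monomials of degree at most $\delta$ in them, so that $\delta^N/N!\le J\le(\delta+1)^N$. No nontrivial linear combination of the $f_i$ vanishes on $Sy$. Hence there are $s_1,\dots,s_J\in S^{-1}$ with
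\[
\Delta=\det(s_jf_i)\ \in\ \A\smallsetminus\{0\}.
\]
By \eqref{e:subst}, each entry has size at most $\delta(2E)^N$. Thus $\size\Delta\le J\delta(2E)^N+J\log J$.

\medskip
\noindent\emph{The determinant is too small.}
Write $s_ju_l=u_l+p\theta_{jl}$ for $l\le d$, where $\theta_{jl}\in\Z_p\langle u\rangle$. Since $s_j$ fixes the other coordinates, Taylor's formula gives
\[
s_jf_i=\sum_{\alpha\in\mathbb N^d}p^{|\alpha|}\,\theta_j^\alpha\,\frac{\partial^\alpha f_i}{\alpha!},\qquad\frac{\partial^\alpha f_i}{\alpha!}\in\Z_p\langle u\rangle .
\]
Expand $\Delta$ by multilinearity. Only terms involving $J$ distinct multi-indices $\alpha$ survive. For large $J$, the lengths of $J$ distinct elements of $\mathbb N^d$ sum to at least $cJ^{1+1/d}$, where $c=c(d)>0$. Hence $\|\Delta\|\le p^{-cJ^{1+1/d}}$.

Comparing this with Lemma~\ref{l:liouville} gives $J^{1/d}=O(\delta E^N)$ as $r\to\infty$. Since $N\ge d+1$, we also have $\delta^{1+1/d}=O(J^{1/d})$. Therefore $E^{2N}\le\delta^{1/d}=O(E^N)$, which is absurd. \qed

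\section{Completing the proof of Theorem C}\label{s:C}

We begin by using Corollary~\ref{c:B} to rule out invariant functions.

\begin{lemma}\label{l:noinv}
If $A$ and $B$ are commuting nonabelian free subgroups of $\Aut(\C^3)$, then $A$ fixes no nonconstant rational function.
\end{lemma}

\begin{proof}
Suppose that $A$ fixes a nonconstant function $P/Q$, with $P$ and $Q$ coprime polynomials. Then $A$ acts on $P$ and $Q$ by characters. After replacing $A$ by $[A,A]$, it fixes a nonconstant polynomial.

Let $F$ be the algebraic closure of $\C(x)^A$ in $\C(x)=\C(x_1,x_2,x_3)$. This field is preserved by $B$. After passing to a subgroup of finite index, $A$ acts trivially on it. Let $Y$ be the spectrum of the subring $F[x_1,x_2,x_3]$ of $\C(x)$. This is a geometrically integral affine variety over $F$ on which $A$ acts faithfully, and it has dimension $1$ or $2$. Since $\overline F\cong\C$, Corollary~\ref{c:B}(2) applies to $Y_{\overline F}$. It excludes dimension $1$.

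Thus $F$ is the function field of a smooth projective curve $\mathcal C$. Consider the set of poles on $\mathcal C$ of the elements of $F\cap\C[x]$. It is nonempty and $B$-invariant. It is also finite, because it avoids the image of the dominant rational map $\C^3\dashrightarrow\mathcal C$. The stabiliser of a nonempty finite set in $\Aut(\mathcal C)$ is virtually solvable. So a nonabelian subgroup $B'<B$ acts trivially on $F$. Then $A\times B'$ acts faithfully on the affine surface $Y_{\overline F}$, again contradicting Corollary~\ref{c:B}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Suppose that $A\times B<\Aut(\C^3)$, where $A$ and $B$ are free of rank two. Choose a ring $R$ as in Section~\ref{s:zero} over which both groups are defined. They act on $R[x]$, and diagonally on $R[x,x']$, where $x$ and $x'$ are triples of variables.

Shrink $A$ and $B$ to groups of rank two that are steady on $R[x,x']$. By Lemma~\ref{l:noinv}, they are also steady on $R[x]$, with fixed field $\Frac R$. Choose bases. By Proposition~\ref{p:drift} we may assume that $A$ has zero drift. The diagonal action has the same degrees, so it has zero drift too.

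\medskip
\noindent\emph{Step 1: $A$ has three independent invariants on $\C^3\times\C^3$.}
Let $T$ be the Tate algebra attached to $R[x]$ in Section~\ref{s:zero}. Let $A_0<A$ and $B_0<B$ be subgroups of finite index obtained from Lemma~\ref{l:ring}. Their logarithms lie in the three-dimensional space $V^{\rm vert}$ spanned by the $\partial/\partial x_i$. Proposition~\ref{p:alg} gives $V(A_0)=V^{\rm vert}$.

Let $B_1<B_0$ be minimal. By Lemma~\ref{l:three}, $V(B_1)=V^{\rm vert}$ as well. Now apply Lemma~\ref{l:cent} to $B_1$. The field $\K$ in that lemma consists of the meromorphic functions of $\tau$ alone. Hence $L(A_0)$ spans a space of dimension at most three over $\K$.

In the diagonal action, a vector field $\sum a_i(\tau,x)\,\partial/\partial x_i$ is replaced by
\[\sum a_i(\tau,x)\,\partial/\partial x_i+\sum a_i(\tau,x')\,\partial/\partial x_i'.\]
This operation is $\K$-linear and respects brackets. So $\dim V(A_0)\le3$ for the diagonal action. Applying Proposition~\ref{p:alg} to $R[x,x']$, we find that the fixed field of $A$ has transcendence degree at least $6-3=3$ over $\Frac R$. Thus there are $A$-invariant rational functions $P_i/Q_i$ on $\C^3\times\C^3$, for $i=1,2,3$, whose differentials are independent.

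\medskip
\noindent\emph{Step 2: $B$ has bounded degree.}
Let $\Sigma\subsetneq\C^3\times\C^3$ be a closed set outside which the $Q_i$ do not vanish and these differentials are pointwise independent. For $b\in B$, the graph $\Gamma_b=\{(x,bx)\}$ is $A$-invariant, and it is $A$-equivariantly isomorphic to $\C^3$.

Suppose that $\Gamma_b\not\subset\Sigma$. By Lemma~\ref{l:noinv}, each $P_i/Q_i$ has a constant value $c_i$ on $\Gamma_b$. The common zero set of the polynomials $P_i-c_iQ_i$ is smooth of dimension three outside $\Sigma$, so $\Gamma_b$ is one of its components. B\'ezout's theorem then bounds $\deg\Gamma_b$ independently of $b$. This also bounds $\deg b$, which is the degree of the graph of $b$ over a general line.

To treat the remaining elements, put $\Sigma_{b'}=\{(x,x'):(x,b'x')\in\Sigma\}$. By noetherianity there is a finite set $B^*\subset B$ with
\[\bigcap_{b'\in B^*}\Sigma_{b'}=\bigcap_{b'\in B}\Sigma_{b'}.\]
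Suppose that, for some $b$, we had $\Gamma_{b'b}\subset\Sigma$ for all $b'\in B^*$. Then the same would hold for all $b'\in B$, so $\Sigma$ would contain every graph. But $B$ has no nonconstant invariants, so the union of the graphs is Zariski dense by Lemma~\ref{l:artin}. Hence for each $b\in B$ there is $b'\in B^*$ with $\Gamma_{b'b}\not\subset\Sigma$. It follows that $\deg b$ is bounded on $B$.

\medskip
\noindent\emph{Step 3: the contradiction.}
By Step 2, the polynomials $bx_i$ span a finite-dimensional space. The Zariski closure of $B$ in the general linear group of this space is an algebraic group that acts faithfully on $\C^3$ and commutes with $A$. Its identity component is not solvable, so it has an algebraic subgroup $G$ isomorphic to $\SL_2(\C)$ or $\PGL_2(\C)$.

The group $G$ contains a nonabelian free group. By Lemma~\ref{l:noinv}, it therefore has no nonconstant rational invariants. By Rosenlicht's theorem \cite{Ros}, it has an open orbit $O$. This orbit is the quotient of $\SL_2(\C)$ by a finite subgroup, so it is affine. Hence $\C^3\smallsetminus O$ is either empty or a hypersurface. In the second case its reduced equation would be a nonconstant invariant, since $G$ has no nontrivial characters.

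So $O=\C^3$. But $O$ is homotopy equivalent to a closed orientable $3$-manifold, whereas $\C^3$ is contractible.
\end{proof}

\end{document}
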